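\documentclass[10pt, twoside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\bbr}{\mathbb{R}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\eps}{\epsilon}
\newcommand{\Ao}{\mathring{A}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\arccot}{arccot}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Conjecture}[Theorem]{Conjecture}
\newtheorem{Remark}[Theorem]{Remark}

\begin{document}

\title[The minimal volume of anti-de Sitter four-manifolds]{The minimal volume of globally hyperbolic anti-de Sitter four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $N$ be a four-dimensional maximal globally hyperbolic anti-de Sitter spacetime with a compact Cauchy hypersurface $\calS_0$. We prove that the volume of $N$ is at least $\frac43 v_3\|\calS_0\|$, where $\|\calS_0\|$ is the simplicial volume and $v_3$ the volume of the regular ideal tetrahedron, and that equality holds exactly when $N$ is Fuchsian. This settles the four-dimensional case of a conjecture of Mondello and Tholozan. The proof uses a curvature flow with a time dependent curvature function, which carries the maximal hypersurface through a hypersurface of scalar curvature almost bounded below by $-6$ to an almost convex one.
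\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

We prove a sharp topological lower bound for the volume of a four-dimensional anti-de Sitter spacetime by means of the curvature flow
\begin{equation}\label{flow}
\begin{split}
\dot x&=F(t,\kappa)\,\nu,\\
x(0)&=x_0 .
\end{split}
\end{equation}
Here $x_0$ embeds the maximal Cauchy hypersurface, $\nu$ is the past directed normal and $\kappa=(\kappa_i)$ are the principal curvatures. The curvature function $F$, see Definition \ref{DefF}, changes slowly in time from a multiple of the mean curvature to an approximation of the smallest principal curvature.

The ambient space $N$ is a connected, oriented and time oriented Lorentzian manifold of constant sectional curvature $-1$. It is assumed to be globally hyperbolic with a compact Cauchy hypersurface and to have no proper extension with these properties. We call such an $N$ an \emph{MGHC anti-de Sitter spacetime}. It has finite volume and contains exactly one Cauchy hypersurface $\calS_0$ of vanishing mean curvature, see section \ref{Notation}.

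The spacetime is \emph{Fuchsian} if $\calS_0$ is totally geodesic. In dimension $n+1$ this means that $\calS_0$ carries a hyperbolic metric $g_{\rm hyp}$ and that
\begin{equation}
N=\left(-\tfrac\pi2,\tfrac\pi2\right)\times\calS_0,\qquad \bar g=-dr^2+\cos^2 r\; g_{\rm hyp}.
\end{equation}
Mondello and Tholozan conjectured that these spacetimes minimize the volume \cite[Conjecture B]{MT}.

\begin{Conjecture}\label{Conj}
Let $N$ be an MGHC anti-de Sitter spacetime of dimension $n+1\ge4$ whose Cauchy hypersurface is homeomorphic to a closed hyperbolic manifold $X$. Then
\begin{equation}
\Vol(N)\ge \Vol(X)\int_{-\pi/2}^{\pi/2}\cos^n r\,dr,
\end{equation}
with equality if and only if $N$ is Fuchsian.
\end{Conjecture}

In \cite{MT} the constant is printed as $\frac\pi2$, the value of the integral for $n=2$. We have written the constant that the equality statement requires. For $n=3$ it is $\frac43$.

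From now on $n=3$. Let $\|\calS_0\|$ be the simplicial volume, let $v_3$ be the volume of the regular ideal tetrahedron in $\mathbb H^3$, and set
\begin{equation}
V_0=v_3\|\calS_0\| .
\end{equation}
If $\calS_0$ is homeomorphic to a hyperbolic manifold $X$, then $V_0=\Vol(X)$ by the theorem of Gromov and Thurston \cite{Gromov}. Our main result needs no assumption on the topology.

\begin{Theorem}\label{Main}
Every four-dimensional MGHC anti-de Sitter spacetime $N$ satisfies
\begin{equation}\label{MainIneq}
\Vol(N)\ge\tfrac43V_0 ,
\end{equation}
and equality holds if and only if $N$ is Fuchsian. In particular, Conjecture \ref{Conj} is true for $n=3$.
\end{Theorem}

The inequality is the sum of two estimates, one for each side of $\calS_0$. We write $H_k$ for the $k$-th elementary symmetric polynomial of the principal curvatures.

\begin{Theorem}\label{Half}
For $N$ as in Theorem \ref{Main}, the past and the future of $\calS_0$ satisfy
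\begin{equation}\label{HalfIneq}
\Vol(I^-(\calS_0))-\tfrac23\int_{\calS_0}H_3\ge\tfrac23V_0,\qquad
\Vol(I^+(\calS_0))+\tfrac23\int_{\calS_0}H_3\ge\tfrac23V_0 .
\end{equation}
\end{Theorem}

We turn to earlier work and to the method of proof.

Three-dimensional MGHC anti-de Sitter spacetimes were classified by Mess \cite{Mess}. Whether the Fuchsian ones have least volume was asked in \cite[Question 4.2]{Questions}. Bonsante, Seppi and Tamburelli \cite{BST} described the coarse behaviour of the volume, and Mondello and Tholozan \cite{MT} answered the question by proving $\Vol(N)\ge\pi^2|\chi(\calS_0)|$. Their proof uniformizes the leaves of the constant mean curvature foliation and applies the Gauss--Bonnet theorem to them, so it is tied to surfaces. The volume in higher dimensions was studied by Mazzoli and Viaggi \cite{MV}. To our knowledge Conjecture \ref{Conj} was open for every $n\ge3$.

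The analytic idea comes from Makowski's work on volume preserving flows \cite{Mak}, which builds on Ecker and Huisken \cite{EH} and Gerhardt \cite{Gerh}. If the timelike sectional curvatures are non-positive, then the zeroth order term in the evolution equation of the curvature function has a favourable sign. Makowski deduces that two-sided bounds for the curvature function survive a time dependent forcing, without any preserved convexity, and that these bounds and barriers confine the flow \cite[Lemma 4.2, Remark 4.3]{Mak}. We use the same term to absorb a change of the curvature function itself. This gives $-\delta\le F\le0$ for a prescribed small $\delta$. Hence the flow moves to the future, and we can steer its principal curvatures along a moving cone in $\bbr^3$.

We steer them according to the functional
\begin{equation}
W(M)=\tfrac13\int_M(2+H_2).
\end{equation}
First we reach a hypersurface on which, up to small errors, $H_2=0$. Its scalar curvature is then $-6$, and Perelman's work gives $W\ge\frac23V_0$. Next we pass to an almost convex hypersurface through hypersurfaces with $H_3\le0$, and $W$ increases. Finally, the past parallel hypersurfaces of a convex hypersurface exist up to distance $\frac\pi2$. The volume they sweep out bounds $W$ by the left side of the first inequality in \eqref{HalfIneq}.

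Several other ingredients have precedents. Parallel surfaces of the boundary of the convex core are used for volume computations in \cite{BST}. Fischer and Moncrief \cite{FM} bound the volume of Cauchy hypersurfaces below through their scalar curvature. Adding a small multiple of the mean curvature to gain uniform ellipticity is a classical device, compare \cite{Trud}. Our curvature estimate is modelled on Ishihara's estimate for maximal hypersurfaces \cite{Ish}.

We do not prove Conjecture \ref{Conj} for $n\ge4$. Section \ref{Examples} contains an example showing that the Euler characteristic, which governs the case $n=2$, does not give the corresponding bound for $n=4$.

\section{Notation and Definitions}\label{Notation}

We use the sign conventions of \cite{Gerh, Mak}. A spacelike hypersurface $M\subset N$ has induced metric $g_{ij}$, measure $d\mu$, volume $|M|$ and past directed unit normal $\nu$. Its shape operator $A=(h^j_i)$ is given by $\nu_i=h_i^kx_k$ and has eigenvalues $\kappa_1\le\kappa_2\le\kappa_3$. We write $H=H_1$, $H_0=1$, and $\Ao$ for the trace free part of $A$, so that
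\begin{equation}\label{H2}
H_2=\tfrac12(H^2-|A|^2)=\tfrac13H^2-\tfrac12|\Ao|^2 .
\end{equation}
By the Gauss equation the principal planes have curvature $-1-\kappa_i\kappa_j$, and the scalar curvature is
\begin{equation}\label{Gauss}
R=-6-2H_2 .
\end{equation}
In an orthonormal eigenframe, the Codazzi equation and the Ricci identity give $h_{ii;jj}=h_{jj;ii}+(\kappa_j-\kappa_i)(1+\kappa_i\kappa_j)$. Hence, for fixed $j$ and any numbers $w_i$,
\begin{equation}\label{Simons}
\sum_iw_ih_{ii;jj}=\sum_iw_ih_{jj;ii}+\kappa_j\sum_iw_i(1-\kappa_i^2)+(\kappa_j^2-1)\sum_iw_i\kappa_i .
\end{equation}

Apart from standard parabolic theory, the proof of \eqref{MainIneq} uses two known theorems. The first is due to Andersson, Barbot, B\'eguin and Zeghib \cite{ABBZ}.

\begin{Theorem}\label{CMC}
An MGHC anti-de Sitter spacetime has a surjective time function $\tau:N\to\bbr$ whose level sets $\calS_s=\{\tau=s\}$ are smooth spacelike Cauchy hypersurfaces with $H\equiv s$.
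\end{Theorem}

The linearization $-\Delta+|A|^2+3$ of $H$ on a leaf is invertible, and the preimage of the constant $1$ is positive. By the implicit function theorem $\tau$ is therefore smooth with timelike gradient, compare \cite[Section 10]{Mak}. Thus $N=\bbr\times\calS_0$ with
\begin{equation}
\bar g=e^{2\psi}\{-d\tau^2+\sigma_{ij}(\tau,x)\,dx^idx^j\}.
\end{equation}
A \emph{graph} will always be a smooth spacelike hypersurface $M=\{\tau=u(x):x\in\calS_0\}$. We denote by $V^-(M)$ the volume of $\{\tau<u\}$.

The second theorem is a consequence of Perelman's Ricci flow with surgery \cite{Per}, see \cite[Section 93]{KL} and \cite{AST}.

\begin{Theorem}\label{Perelman}
A closed, oriented Riemannian three-manifold $M$ with $R\ge-6$ satisfies $|M|\ge v_3\|M\|$.
\end{Theorem}

We also record the usual upper bound
\begin{equation}\label{Upper}
\Vol(N)\le\tfrac43|\calS_0| .
\end{equation}
Indeed, every point is joined to $\calS_0$ by a maximizing normal geodesic, and this has no focal point in its interior. Along it the Jacobian of the normal exponential map is $\prod_i(\cos r\pm\kappa_i\sin r)$. The factors are non-negative with sum $3\cos r$. So $r\le\frac\pi2$ and the Jacobian is at most $\cos^3r$.

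Next we construct the curvature function. For $\kappa\in\bbr^3$ let $\mathring\kappa=\kappa-\frac H3(1,1,1)$ and
\begin{equation}
G_1=\tfrac13H,\qquad G_2=\tfrac13H-\tfrac1{\sqrt6}|\mathring\kappa|,\qquad G_3=\min_i\kappa_i .
\end{equation}
Let $P=\{w\in\bbr^3:w_i\ge0,\ \sum w_i=1\}$. Then $G_1$, $G_2$, $G_3$ are the minima of $w\cdot\kappa$ as $w$ ranges over the centre of the triangle $P$, its inscribed disc, and all of $P$ respectively. Consequently the $G_k$ are symmetric, concave and homogeneous of degree one, their gradients lie in $P$ almost everywhere, and
\begin{equation}\label{Gprop}
G_1\ge G_2\ge G_3,\qquad G_k(\kappa+s(1,1,1))=G_k(\kappa)+s .
\end{equation}

Fix a smooth function $\chi:\bbr\to[0,1]$ that vanishes on $(-\infty,0]$, is strictly increasing on $[0,1]$ and equals $1$ on $[1,\infty)$. Since $1-\chi\ge0$, Taylor's formula gives
\begin{equation}\label{chi}
\chi'\le c_\chi\sqrt{1-\chi},\qquad c_\chi=(2\sup|\chi''|)^{1/2}.
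\end{equation}

\begin{Definition}\label{DefF}
For $0<\delta\le10^{-4}$ let $T=2c_\chi/\delta$ and
\begin{equation}
a(t)=\chi(t/T),\qquad b(t)=\chi(t/T-1),\qquad G^t=(1-a)G_1+(a-b)G_2+bG_3 .
\end{equation}
Let $\rho\ge0$ be a smooth radial function on $\bbr^3$ with integral one and support in the ball of radius $\delta$. We define
\begin{equation}
F(t,\kappa)=\delta H+(G^t*\rho)(\kappa).
\end{equation}
\end{Definition}

So $G^t$ passes from $G_1$ to $G_2$ on $[0,T]$, and from $G_2$ to $G_3$ on $[T,2T]$. The function $F$ is smooth, and it is symmetric and concave in $\kappa$. It therefore defines a smooth concave function of the second fundamental form \cite[Chapter 2.1]{Gerh}. Its derivative $F^{ij}$ has the eigenvalues $F_i=\partial F/\partial\kappa_i$. By $\partial_tF$ we mean the derivative at fixed $\kappa$.

\begin{Lemma}\label{Fprop}
Let $\theta(t)=\delta+\frac13(1-a(t))$. Then
\begin{itemize}
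\item[(i)] $F_i\ge\theta$ and $\sum F_i=1+3\delta$;
\item[(ii)] $|F-\delta H-G^t|\le\delta$, and $F\le(\delta+\frac13)H$ with equality for $t=0$;
\item[(iii)] $|\sum F_i\kappa_i-F|\le\delta$;
\item[(iv)] $-\delta\sum F_i(1+\kappa_i^2)\le\partial_tF\le0$.
\end{itemize}
\end{Lemma}
\begin{proof}
Let $\tilde G_k=G_k*\rho$. Then $D\tilde G_k\in P$, $|\tilde G_k-G_k|\le\delta$ and $G_1=\tilde G_1\ge\tilde G_2\ge\tilde G_3$. This gives (i), (ii) and $\partial_tF\le0$. By Euler's relation,
\begin{equation}\label{Euler}
|\kappa\cdot D\tilde G_k(\kappa)-\tilde G_k(\kappa)|=\Bigl|\int y\cdot DG_k(\kappa-y)\rho(y)\,dy\Bigr|\le\delta ,
\end{equation}
which proves (iii).

Now let $(k-1)T\le t\le kT$ with $k\in\{1,2\}$, and put $s=\chi(t/T-k+1)$. Then $F=\delta H+(1-s)\tilde G_k+s\tilde G_{k+1}$. Let $\kappa_1\le\kappa_2\le\kappa_3$, $w=D\tilde G_k(\kappa)$ and $Q=\sum w_i\kappa_i^2$. Concavity and symmetry imply $w_1\ge w_2\ge w_3$, hence $w_1\ge\frac13$. Therefore $w\cdot\kappa\le\sqrt Q$ and $|\kappa_1|\le\sqrt{3Q}$. With \eqref{Euler} we obtain
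\begin{equation}
\tilde G_k-\tilde G_{k+1}\le\tilde G_k-\tilde G_3\le w\cdot\kappa-\kappa_1+2\delta\le3\sqrt Q+2\delta .
\end{equation}
Since $(1-s)Q\le\sum F_i\kappa_i^2$, it follows from \eqref{chi} that
\begin{equation}
-\partial_tF\le\frac{c_\chi}{T}\Bigl(3\bigl({\textstyle\sum} F_i\kappa_i^2\bigr)^{1/2}+2\delta\Bigr)\le\frac{2c_\chi}T\Bigl(1+\sum F_i\kappa_i^2\Bigr).
\end{equation}
The choice of $T$ and (i) give (iv).
\end{proof}

\section{Evolution equations}

Consider a smooth family of graphs $M_t$ moving by $\dot x=\varphi\nu$. A dot denotes the total time derivative. In curvature $-1$ the general formulae, see \cite[Chapter 2.3]{Gerh} or \cite[Section 3]{Mak}, become
\begin{equation}\label{Ev}
\tfrac d{dt}d\mu=\varphi H\,d\mu,\qquad \dot h_i^j=\varphi_{;i}^{\ \ j}-\varphi\,(h_i^kh_k^j+\delta_i^j).
\end{equation}
Let $I_k(M)=\int_MH_k\,d\mu$. The next formulae are the Lorentzian form of those of Reilly \cite{Reilly}.

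\begin{Lemma}\label{Var}
There holds $\frac d{dt}V^-=-\int_{M_t}\varphi$, and
\begin{equation}
\begin{aligned}
\dot I_0&=\int_{M_t}\varphi H,&\qquad \dot I_1&=\int_{M_t}\varphi\,(2H_2-3),\\
\dot I_2&=\int_{M_t}\varphi\,(3H_3-2H),&\qquad \dot I_3&=-\int_{M_t}\varphi H_2 .
\end{aligned}
\end{equation}
\end{Lemma}
\begin{proof}
The first formula is the first variation of the enclosed volume. By the Codazzi equation the tensor $H_k^{ij}=\partial H_k/\partial h_{ij}$ is divergence free. It satisfies
\begin{equation}
H_k^{ij}g_{ij}=(4-k)H_{k-1},\qquad H_k^{ij}h_{il}h^l_j=HH_k-(k+1)H_{k+1},
\end{equation}
where $H_4=0$. Insert \eqref{Ev} and integrate by parts.
\end{proof}

\begin{Corollary}\label{ZW}
The functionals
\begin{equation}
Z=V^--\tfrac13(I_1+2I_3),\qquad W=\tfrac13(2I_0+I_2)
\end{equation}
satisfy $\dot Z=0$ and $\dot W=\int_{M_t}\varphi H_3$.
\end{Corollary}

Note that $Z(\calS_0)$ is the left side of the first inequality in \eqref{HalfIneq}.

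For graphs, the flow \eqref{flow} is equivalent to the scalar problem
\begin{equation}\label{scalar}
\frac{\partial u}{\partial t}=-e^{-\psi}vF,\qquad u(0,\cdot)=0,
\end{equation}
where $v^2=1-\sigma^{ij}u_iu_j$. This is parabolic, so it has a smooth solution on a maximal interval $[0,T^*)$, see \cite[Chapter 2.5]{Gerh}. By \eqref{Ev} the speed satisfies
\begin{equation}\label{EvF}
\dot F-F^{ij}F_{;ij}=-F\sum F_i(1+\kappa_i^2)+\partial_tF .
\end{equation}

\section{Height estimates and bounds for the curvature function}

All later estimates rest on the following analogue of \cite[Lemma 4.2]{Mak}.

\begin{Lemma}\label{Fbound}
Along the flow \eqref{flow} we have
\begin{equation}
-\delta\le F\le0\qquad\text{and}\qquad H\ge-3\delta .
\end{equation}
\end{Lemma}
\begin{proof}
Let $Lf=\dot f-F^{ij}f_{;ij}+f\sum F_i(1+\kappa_i^2)$. By \eqref{EvF} and Lemma \ref{Fprop} (iv),
\begin{equation}
LF\le0\le L(F+\delta).
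\end{equation}
Since $F=0$ at $t=0$, the maximum principle gives the bounds for $F$. The bound for $H$ follows from Lemma \ref{Fprop} (ii).
\end{proof}

The leaves $\calS_s$ will serve as barriers. At a maximum point of $\tau$ on a graph $M$, the graph touches a leaf from the past, so its second fundamental form is at least that of the leaf. At a minimum point the opposite inequality holds. In particular,
\begin{equation}\label{touch}
\min_MH\le\tau_{|M}\le\max_MH .
\end{equation}

\begin{Lemma}\label{Leaves}
On $\calS_0$ we have $\kappa_3\le\sqrt3$. On $\calS_s$ with $s\ge3$ we have $\kappa_1\ge-1$.
\end{Lemma}
\begin{proof}
On $\calS_s$, formula \eqref{Simons} with $w_i=1$ reads
\begin{equation}
0=\sum_ih_{jj;ii}+\kappa_j(3-|A|^2)+(\kappa_j^2-1)s .
\end{equation}
At a maximum of $\kappa_3$ we have $h_{33;ii}\le0$. For $s=0$ this yields $\kappa_3(3-|A|^2)\ge0$, and the first claim follows. At a minimum of $\kappa_1$ we have $h_{11;ii}\ge0$. If $s\ge3$, then $|A|^2\ge3$, so $\kappa_1<-1$ would make the right side positive.
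\end{proof}

\begin{Proposition}\label{Height}
The flow moves to the future and stays in the compact set $\{0\le\tau\le2/\delta\}$.
\end{Proposition}
\begin{proof}
Since $F\le0$, the function $u$ is non-decreasing in $t$. Suppose $M_t$ touches $\calS_{2/\delta}$ for a first time. At the point of contact $H\ge2/\delta$ and $\kappa_1\ge-1$. Hence $F\ge\delta H+\kappa_1-\delta>0$, which contradicts Lemma \ref{Fbound}.
\end{proof}

\section{Gradient estimates}

Let $\eta$ be the future directed unit normal field of the leaves $\calS_s$. On a graph we set $\tilde v=v^{-1}=\langle\eta,\nu\rangle\ge1$.

\begin{Lemma}\label{Gradient}
Let $M$ be a graph with $|\tau|\le\Lambda$ and $|A|\le\Lambda$. Then $\tilde v\le c(N,\Lambda)$.
\end{Lemma}
\begin{proof}
On $M$ we have $|\nabla\tau|=e^{-\psi}\sqrt{\tilde v^2-1}$. In a fixed Riemannian metric on $\{|\tau|\le\Lambda\}$, the normal and the unit tangent vectors of $M$ have length at most $c\tilde v$. Differentiating $\tilde v=\langle\eta,\nu\rangle$ therefore gives
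\begin{equation}
|\nabla\tilde v|\le|A|\tilde v+c\tilde v^2\le c'\tilde v^2 .
\end{equation}
At a maximum of $\tilde ve^{\beta\tau}$, where $\beta>0$, it follows that $\beta e^{-\psi}\sqrt{\tilde v^2-1}\le c'\tilde v$. If $\beta=\beta(N,\Lambda)$ is large, then $\tilde v\le2$ at this point. Hence $\tilde v\le2e^{2\beta\Lambda}$ on $M$.
\end{proof}

The lemma also controls parallel hypersurfaces. This gives our lower bound for the volume of a past set.

\begin{Lemma}\label{Parallel}
Let $M$ be a graph with $\kappa_1\ge-\eps$, where $\eps>0$. Then
\begin{equation}
V^-(M)\ge\int_0^{\arccot\eps}\int_M\prod_i(\cos r+\kappa_i\sin r)\,d\mu\,dr .
\end{equation}
\end{Lemma}
\begin{proof}
Fix $r'<\arccot\eps$ and consider $x_r=\exp(r\nu)$ for $0\le r\le r'$, as long as it is defined on all of $M$. By the Jacobi equation, $x_r$ is a spacelike immersion with normal $\partial_rx_r$. Its volume element and principal curvatures are
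\begin{equation}
\prod_i(\cos r+\kappa_i\sin r)\,d\mu\qquad\text{and}\qquad\frac{\kappa_i\cos r-\sin r}{\cos r+\kappa_i\sin r}.
\end{equation}
The projection of $x_r$ to $\calS_0$ is a local diffeomorphism homotopic to a diffeomorphism. Hence it is a diffeomorphism, and $x_r(M)$ is a graph.

The principal curvatures are bounded for $r\le r'$. By \eqref{touch} and Lemma \ref{Gradient}, the vectors $\partial_rx_r$ stay in a compact subset of $TN$. So $x_r$ is defined up to $r'$. Now integrate the first formula of Lemma \ref{Var} with $\varphi=1$, use $V^-\ge0$, and let $r'\to\arccot\eps$.
\end{proof}

\section{Curvature estimates}

The exact dependence on $\delta$ in the next estimate will be important.

\begin{Proposition}\label{Curv}
Along the flow \eqref{flow} we have $|A|\le9\,\theta(t)^{-1/2}\le9\,\delta^{-1/2}$.
\end{Proposition}
\begin{proof}
We claim that $\kappa_3<2\theta^{-1/2}$. Since $\theta\le1$, this holds at $t=0$ by Lemma \ref{Leaves}. Suppose that equality occurs for a first time at some point, and choose an orthonormal eigenframe there.

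Extend $e_3$ by radial parallel transport to a time independent vector field $\xi$. The function $h(\xi,\xi)/g(\xi,\xi)$ is at most $\kappa_3$, with equality at our point. Since $\theta$ is non-increasing, we obtain $\dot h_3^3\ge0$ and $h_{33;ii}\le0$ there. Concavity gives $F_{;33}\le\sum F_ih_{ii;33}$. From \eqref{Ev} and \eqref{Simons} we infer
\begin{equation}
0\le\kappa_3\sum F_i(1-\kappa_i^2)+(\kappa_3^2-1)\sum F_i\kappa_i-F(\kappa_3^2+1).
\end{equation}
By Lemmata \ref{Fprop} and \ref{Fbound} we have $|F|\le\delta$, $|\sum F_i\kappa_i|\le2\delta$ and $\sum F_i\kappa_i^2\ge\theta\kappa_3^2=4$. Moreover $2\le\kappa_3\le2\delta^{-1/2}$. Hence
\begin{equation}
0\le\kappa_3(3\delta-3)+6\delta\kappa_3^2\le\kappa_3\bigl(3\delta-3+12\sqrt\delta\bigr)<0 .
\end{equation}
This contradiction proves the claim. Finally $\kappa_1\ge H-2\kappa_3\ge-5\theta^{-1/2}$, so $|A|^2\le75\,\theta^{-1}$.
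\end{proof}

\section{Higher order estimates}

\begin{Proposition}
For every $\delta$ the flow \eqref{flow} has a smooth solution on $[0,2T]$.
\end{Proposition}
\begin{proof}
Suppose $T^*\le2T$. Propositions \ref{Height} and \ref{Curv} and Lemma \ref{Gradient} bound $u$, $\tilde v$ and $|A|$ on $[0,T^*)$. The second fundamental form of a graph equals $-e^\psi\tilde v\,u_{,ij}$ plus a smooth function of $(x,u,Du)$. Hence $u$ is bounded in $C^2(\calS_0)$.

The right side of \eqref{scalar} is smooth in all its arguments and convex in $D^2u$. It is uniformly elliptic along the solution by Lemma \ref{Fprop} (i). The Evans--Krylov estimates \cite[Section 5.5]{Krylov} and Schauder theory bound all derivatives of $u$ on $[\frac12T^*,T^*)$. So the solution extends beyond $T^*$, a contradiction.
\end{proof}

These higher order bounds depend on $\delta$ and will not be used again.

\section{The volume inequality}

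From now on $c$ denotes constants that depend on $N$ and $\chi$, but not on $\delta$ or $t$. On $[0,2T]\times\calS_0$ we use the measure
\begin{equation}
dV=-F\,d\mu_t\,dt\ge0 ,
\end{equation}
and $\int_Jf\,dV$ is the integral over $J\times\calS_0$. By Lemma \ref{Var} the total mass of $dV$ is $V^-(M_{2T})-V^-(M_0)\le\Vol(N)\le c$.

We compare the principal curvatures with a nearby point of the cone $\{G^t=0\}$. Set
\begin{equation}
\gamma=G^t(\kappa),\qquad\lambda=\kappa-\gamma\,(1,1,1),\qquad q=1+|A| .
\end{equation}
Then $G^t(\lambda)=0$ by \eqref{Gprop}. Without an argument, $H_k$ still means $H_k(\kappa)$. Proposition \ref{Curv} gives
\begin{equation}\label{q}
\delta q^2\le c\sqrt\delta\,q\le c .
\end{equation}

\begin{Lemma}\label{Pointwise}
The following relations hold along the flow.
\begin{itemize}
\item[(i)] For all $t$ we have $|\gamma|\le2\delta q$ and
\[H_2(\lambda)-c\delta q^2\le H_2\le H_2(\lambda)+6\delta .\]
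\item[(ii)] For $0\le t\le T$ we have
\[H(\lambda)=\sqrt{3/2}\;a\,|\Ao|,\qquad H_2(\lambda)=-\tfrac12(1-a^2)|\Ao|^2 .\]
\item[(iii)] For $T\le t\le2T$ we have $H_3(\lambda)\le0\le H_2(\lambda)$, $q\le2(1+H)$, and
\[H_3\le H_3(\lambda)+c\delta q^2,\qquad(1-b)H_2(\lambda)^2\le2H(\lambda)\,|H_3(\lambda)| .\]
\end{itemize}
\end{Lemma}
\begin{proof}
(i) Lemma \ref{Fprop} (ii) and Lemma \ref{Fbound} imply
\begin{equation}\label{gamma}
-2\delta\le\gamma+\delta H\le\delta ,
\end{equation}
so $|\gamma|\le2\delta q$. We have $H_2=H_2(\lambda)+2\gamma H-3\gamma^2$, which gives the lower bound. If $H\ge1$, then $\gamma\le0$ by \eqref{gamma}. If $-3\delta\le H\le1$, then $|\gamma|\le3\delta$. In both cases $2\gamma H\le6\delta$, which gives the upper bound.

(ii) Here $G^t(\lambda)=\frac13H(\lambda)-\frac a{\sqrt6}|\Ao|=0$. The second formula follows from \eqref{H2}.

(iii) Here $(1-b)G_2(\lambda)+b\lambda_1=0$. Since $G_2\ge G_3$, this forces $\lambda_1\le0\le G_2(\lambda)$. The inequality $G_2(\lambda)\ge0$ means that $H(\lambda)\ge0$ and $H_2(\lambda)\ge0$, that is, $|\lambda|\le H(\lambda)$. It also gives $\lambda_1+\lambda_2\ge0$, because $(\frac12,\frac12,0)$ lies in the inscribed disc of $P$. Hence $\lambda_1\le0\le\lambda_2\le\lambda_3$ and $H_3(\lambda)\le0$.

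From $|\lambda|\le H(\lambda)$ and (i) we get $q\le1+H+10\delta q$, and so $q\le2(1+H)$. Next,
\begin{equation}\label{H3}
H_3=H_3(\lambda)+\gamma H_2(\lambda)+\gamma^2H(\lambda)+\gamma^3 .
\end{equation}
By \eqref{gamma} we have $\gamma\le2\delta$. Also $0\le H_2(\lambda)\le cq^2$, $|\gamma|\le2\delta q$ and $\delta q\le c$. So each of the last three terms in \eqref{H3} is at most $c\delta q^2$.

Finally, \eqref{H2} factorizes as
\begin{equation}
H_2(\lambda)=3G_2(\lambda)\bigl(\tfrac13H(\lambda)+\tfrac1{\sqrt6}|\Ao|\bigr)\le2H(\lambda)G_2(\lambda).
\end{equation}
Thus $(1-b)H_2(\lambda)\le2H(\lambda)|\lambda_1|$. Multiplying by $H_2(\lambda)\le\lambda_2\lambda_3$ gives the last inequality.
\end{proof}

The pointwise errors $\delta q^2$ are only bounded. The next lemma and \eqref{q} make their integrals small.

\begin{Lemma}\label{Integral}
For $0\le t\le2T$ we have $|M_t|\le c$. For $T\le t\le2T$ we have
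\begin{equation}
\int_{M_t}q\,d\mu\le c,\qquad\int_{[T,2T]}q\,dV\le c .
\end{equation}
\end{Lemma}
\begin{proof}
Since $(1-a)|A|^2\le3\theta|A|^2\le c$, Lemma \ref{Pointwise} and \eqref{q} show that $H_2\ge-c$ for all $t$. Also $H\ge-3\delta$. By Lemma \ref{Var},
\begin{equation}
|M_t|=|\calS_0|-\int_{[0,t]}H\,dV\le c,\qquad I_1(M_t)=\int_{[0,t]}(3-2H_2)\,dV\le c .
\end{equation}
Moreover $\int_{[T,2T]}H\,dV=|M_T|-|M_{2T}|\le c$. Now use $q\le2(1+H)$.
\end{proof}

\begin{Proposition}\label{Chain}
For $T\le t\le2T$ we have
\begin{align}
W(M_T)&\ge\tfrac23V_0-c\sqrt\delta,\label{A}\\
W(M_{2T})&\ge W(M_t)+\int_{[t,2T]}|H_3(\lambda)|\,dV-c\sqrt\delta,\label{B}\\
Z(\calS_0)&\ge W(M_{2T})-c\sqrt\delta.\label{C}
\end{align}
\end{Proposition}
\begin{proof}
At time $T$ we have $H_2(\lambda)=0$, hence $-c\sqrt\delta\,q\le H_2\le6\delta$. By \eqref{Gauss} the scalar curvature of $M_T$ is at least $-6(1+2\delta)$. After scaling, Theorem \ref{Perelman} gives
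\begin{equation}
|M_T|\ge(1+2\delta)^{-3/2}V_0 .
\end{equation}
Lemma \ref{Integral} gives $I_2(M_T)\ge-c\sqrt\delta$. This proves \eqref{A}.

By Corollary \ref{ZW},
\begin{equation}
W(M_{2T})-W(M_t)=-\int_{[t,2T]}H_3\,dV .
\end{equation}
Lemma \ref{Pointwise} (iii) yields $-H_3\ge|H_3(\lambda)|-c\sqrt\delta\,q$, and \eqref{B} follows from Lemma \ref{Integral}.

At time $2T$ we have $\kappa_1=\gamma$. Hence $|\kappa_1|\le2\delta q\le\eps$ with $\eps=20\sqrt\delta$. We apply Lemma \ref{Parallel} to $M=M_{2T}$. The interval $[\arccot\eps,\frac\pi2]$ has length at most $\eps$, and on it
\begin{equation}
\Bigl|\prod_i(\cos r+\kappa_i\sin r)\Bigr|\le2\eps q^2 .
\end{equation}
Extending the integral to $[0,\frac\pi2]$ therefore changes it by at most $2\eps^2\int_Mq^2\le c\sqrt\delta$. Expanding the product, we find
\begin{equation}
V^-(M)\ge\tfrac23I_0+\tfrac13I_1+\tfrac13I_2+\tfrac23I_3-c\sqrt\delta .
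\end{equation}
This says $Z(M_{2T})\ge W(M_{2T})-c\sqrt\delta$. Since $Z$ is constant along the flow, \eqref{C} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Half}]
Adding the three inequalities, with $t=T$, gives
\begin{equation}\label{Deficit}
Z(\calS_0)\ge\tfrac23V_0+\int_{[T,2T]}|H_3(\lambda)|\,dV-c\sqrt\delta .
\end{equation}
Letting $\delta\to0$ proves the first inequality in \eqref{HalfIneq}. Reversing the time orientation exchanges past and future and changes the sign of $H_3$. This proves the second.
\end{proof}

The sum of the two inequalities in \eqref{HalfIneq} is \eqref{MainIneq}.

\section{Rigidity}

If $N$ is Fuchsian, then $\calS_0$ is hyperbolic and $|\calS_0|=V_0$. So \eqref{Upper} shows that equality holds in \eqref{MainIneq}.

For the converse, assume $\Vol(N)=\frac43V_0$. Then both inequalities in \eqref{HalfIneq} are equalities. We may therefore choose the time orientation so that
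\begin{equation}\label{Assume}
I_3(\calS_0)\le0\qquad\text{and}\qquad Z(\calS_0)=\tfrac23V_0 .
\end{equation}
All limits in this section refer to $\delta\to0$.

\begin{Lemma}\label{Second}
Under the assumption \eqref{Assume} we have
\begin{equation}
I_3(M_{2T})\to0\qquad\text{and}\qquad\int_{[T,2T]}H_2\,dV\to0 .
\end{equation}
\end{Lemma}
\begin{proof}
Let $T\le t\le2T$. By \eqref{B} and \eqref{C} we have $I_2(M_t)\le3W(M_t)\le c$. Lemmata \ref{Pointwise} and \ref{Integral} then give
\begin{equation}\label{H2bound}
0\le\int_{M_t}H_2(\lambda)\,d\mu\le c .
\end{equation}
At time $2T$ we have $H_3(\lambda)=0$ and $|\gamma|\le c\sqrt\delta$. Thus \eqref{H3}, \eqref{H2bound} and Lemma \ref{Integral} imply $|I_3(M_{2T})|\le c\sqrt\delta$.

In the second claim we may replace $H_2$ by $H_2(\lambda)\ge0$, at the cost of an error $c\sqrt\delta$. By \eqref{Deficit} and \eqref{Assume},
\begin{equation}
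\int_{[T,2T]}|H_3(\lambda)|\,dV\le c\sqrt\delta .
\end{equation}
Fix $0<s<1$. On $[T,(2-s)T]$ we have $1-b\ge1-\chi(1-s)>0$. The last inequality of Lemma \ref{Pointwise} (iii), the Cauchy--Schwarz inequality and Lemma \ref{Integral} yield
\begin{equation}
\int_{[T,(2-s)T]}H_2(\lambda)\,dV\le c(s)\,\delta^{1/4}.
\end{equation}
On the remaining interval we use $|F|\le\delta$ and \eqref{H2bound}:
\begin{equation}
\int_{[(2-s)T,2T]}H_2(\lambda)\,dV\le c\,\delta\,sT=2c\,c_\chi s .
\end{equation}
Let first $\delta\to0$ and then $s\to0$.
\end{proof}

\begin{Proposition}
Under the assumption \eqref{Assume} the hypersurface $\calS_0$ is totally geodesic.
\end{Proposition}
\begin{proof}
By Lemma \ref{Var},
\begin{equation}
\int_{[0,T]}H_2\,dV=I_3(M_{2T})-I_3(\calS_0)-\int_{[T,2T]}H_2\,dV .
\end{equation}
By Lemma \ref{Second} the right side tends to $-I_3(\calS_0)\ge0$. On the other hand $H_2\le-\frac12(1-a^2)|\Ao|^2+6\delta$ on $[0,T]$. Hence
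\begin{equation}\label{First}
\int_{[0,T]}(1-a^2)|\Ao|^2\,dV\to0 .
\end{equation}

Define $t_1$ by $a(t_1)=\frac12$. On $[0,t_1]$ we have $\theta\ge\frac16$, so $|A|\le c$ by Proposition \ref{Curv}. Lemma \ref{Pointwise} then gives
\begin{equation}\label{HA}
\bigl|H-\sqrt{3/2}\;a\,|\Ao|\bigr|\le c\delta\qquad\text{on }[0,t_1].
\end{equation}
By \eqref{First}, \eqref{HA} and the Cauchy--Schwarz inequality, $\int_{[0,t_1]}|A|\,dV\to0$. Moreover $|H_k|\le c|A|$ on this interval for $k=1,2,3$. Let $\Omega\subset\{\tau\ge0\}$ be the region between $\calS_0$ and $M_{t_1}$. Lemma \ref{Var} yields
\begin{equation}\label{Limits}
|M_{t_1}|\to|\calS_0|,\qquad I_1(M_{t_1})-3\Vol(\Omega)\to0,\qquad I_2(M_{t_1})\to I_2(\calS_0).
\end{equation}

The vector field $\eta$ has divergence $-\tau$. By the divergence theorem,
\begin{equation}
\int_\Omega\tau=|\calS_0|-\int_{M_{t_1}}\tilde v\,d\mu\le|\calS_0|-|M_{t_1}|\to0 .
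\end{equation}
For every $s>0$ we have $\Vol(\Omega)\le\Vol(\{0\le\tau\le s\})+s^{-1}\int_\Omega\tau$. Hence $\Vol(\Omega)\to0$, and so $I_1(M_{t_1})\to0$. By \eqref{HA} this implies $\int_{M_{t_1}}|A|\to0$. Since $|A|\le c$, it follows that $I_2(M_{t_1})\to0$. Now \eqref{Limits} gives
\begin{equation}
-\tfrac12\int_{\calS_0}|A|^2=I_2(\calS_0)=0 .\qedhere
\end{equation}
\end{proof}

This completes the proof of Theorem \ref{Main}.

\section{Examples}\label{Examples}

Let $(X_1,g_1)$ and $(X_2,g_2)$ be closed, oriented hyperbolic manifolds, where a circle is allowed. The metric
\begin{equation}\label{Product}
-dr^2+\cos^2r\;g_1+\sin^2r\;g_2\qquad\text{on }\left(0,\tfrac\pi2\right)\times X_1\times X_2
\end{equation}
has constant curvature $-1$. The mean curvature of the slices tends to $\mp\infty$ at the two ends, so this is an MGHC anti-de Sitter spacetime.

\begin{Remark}
Equality in only one of the inequalities \eqref{HalfIneq} does not imply that $N$ is Fuchsian. Let $X_1$ be a surface and $X_2$ a circle, so that $V_0=0$. The slices have principal curvatures $(-\cot r,\tan r,\tan r)$, and the maximal one is given by $\cos^2r=2\sin^2r$. For this $r$,
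\begin{equation}
\Vol(I^+(\calS_0))+\tfrac23\int_{\calS_0}H_3=\tfrac13|X_1||X_2|\,(\cos^3r-2\cos r\sin^2r)=0 .
\end{equation}
\end{Remark}

\begin{Remark}
A closed hyperbolic four-manifold has volume $\frac43\pi^2$ times its Euler characteristic $e$. For $n=4$, Conjecture \ref{Conj} therefore reads $\Vol(N)\ge\frac12\pi^3e(\calS_0)$. If $X_1$ and $X_2$ are surfaces, then \eqref{Product} has volume
\begin{equation}
\tfrac\pi{16}|X_1||X_2|=\tfrac14\pi^3e(X_1\times X_2).
\end{equation}
So this inequality fails for general Cauchy hypersurfaces. A proof of the conjecture for $n=4$ has to use more of the topology than the Euler characteristic.
\end{Remark}

\end{document}
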